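# Almost all principally polarized abelian varieties over a finite field are supersingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$ and let $g\to\infty$. We prove that almost all $g$-dimensional principally polarized abelian varieties over $\mathbb F_q$ are isogenous to a power of an explicit supersingular curve or surface, and have automorphism group $\{\pm1\}$. We determine $\log|A_g(\mathbb F_q)|$ up to $O(g)$ for every $q$, and give an explicit asymptotic formula for $|A_g(\mathbb F_q)|$ when $q=p$ or $p^2$. This answers a question of Lipnowski and Tsimerman.

## 1. Introduction

Fix $q=p^r$. The letter $C$ denotes a positive constant that depends only on $q$ and may change from line to line. The same holds for the constants in $O$ and $\asymp$.

Let $A_g$ be the coarse moduli space of principally polarized abelian varieties (ppavs) of dimension $g$. Then
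$$|A_g(\mathbb F_q)|=\sum_{(A,\lambda)/\mathbb F_q}\frac1{|\mathrm{Aut}(A,\lambda)|}.$$
We call such a weighted count a *mass*. Let $\mathrm{Iso}_g(q)$ be the unweighted number of $\mathbb F_q$-isomorphism classes.

### Previous work

Marseglia [Ma] describes the abelian varieties isogenous to a power, in the ordinary case and over $\mathbb F_p$ without real Frobenius eigenvalues. He identifies the enumeration of their principal polarizations as a remaining difficulty.

Lipnowski and Tsimerman [LT] asked for the asymptotics of $\mathrm{Iso}_g(p)$ as $g\to\infty$. They obtained three main results.

- There are only $e^{O(g^2)}$ unpolarized abelian varieties of dimension $g$ over $\mathbb F_p$. Lee [Le] corrected and improved the constant.
- At least for most $p$, one has $\log\mathrm{Iso}_g(p)\gg g^2\log g$. They expected this to be the true order of magnitude.
- For those $p$, assuming a conjecture on numbers of polarizations, almost all ppavs have an isogeny factor $E_0^h$ with $E_0$ an elliptic curve and $h\ge0.99g$.

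To our knowledge, no matching upper bound for $\log \mathrm{Iso}_g(q)$ was known for any $q$.

### New results

Call an abelian variety of dimension $g$ over $\mathbb F_q$ *dominant* if its Frobenius endomorphism $\phi$ satisfies
$$\phi=\sqrt q\ \text{ or }\ \phi=-\sqrt q\quad(q\text{ a square}),\qquad\qquad \phi^2=(-1)^gq\quad(q\text{ not a square}).$$
Such a variety is supersingular. It is isogenous to a power of a simple surface if $q$ is not a square and $g$ is even, and to a power of an elliptic curve otherwise. Let $S_g(q)$ be the mass of the dominant ppavs, and put $\varepsilon_g=(C/g)^{g/2}$.

**Theorem A.** All but a proportion $O(\varepsilon_g)$ of the ppavs of dimension $g$ over $\mathbb F_q$, counted with or without weights, are dominant and have automorphism group $\{\pm1\}$. In particular,
$$|A_g(\mathbb F_q)|=(1+O(\varepsilon_g))\,S_g(q),\qquad \mathrm{Iso}_g(q)=(2+O(\varepsilon_g))\,S_g(q).$$

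**Theorem B.** Put $\gamma_0=\pi e^{3/2}$. Then
$$\log|A_g(\mathbb F_q)|=O(g)+\begin{cases}g^2\log(g\,q^{1/4}/\gamma_0)+\frac g2\log g,& q\text{ a square},\\[2pt] \frac{g^2}2\log(g\sqrt q/\gamma_0)+\frac g2\log g,& q\text{ not a square, } g\text{ even},\\[2pt] \frac{g^2}2\log(g\sqrt q/\gamma_0),& q\text{ not a square, } g\text{ odd}.\end{cases}$$

**Theorem C.** Let $K=\mathbb Q(\sqrt{(-1)^gp})$, with quadratic character $\chi$, and read $L(s,\chi^j)=\zeta(s)$ for even $j$. With relative error $O(\varepsilon_g)$,
$$|A_g(\mathbb F_p)|\sim c_g(p)\cdot\begin{cases}\prod_{j=1}^{g/2}\frac14\zeta_K(1-2j),&g\text{ even},\\[2pt] \prod_{j=1}^{g}\frac12|L(1-j,\chi^j)|,&g\text{ odd},\end{cases}$$
$$|A_g(\mathbb F_{p^2})|\sim2\prod_{j=1}^g\tfrac12|\zeta(1-2j)|\,\big(p^j+(-1)^j\big).$$
Here $c_g(p)=1$ unless $(-1)^gp\equiv1\pmod4$, in which case it is the finite sum (9).

For $r\ge3$ we evaluate the main term $S_g(q)$ only up to a factor $e^{O(g)}$.

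**Theorem D.** All but a proportion $O(\varepsilon_g)$ of the *ordinary* ppavs of dimension $g$ over $\mathbb F_q$ are isogenous to $E_0^g$, where $E_0$ is an elliptic curve of trace $\pm1$. The logarithm of their number is $\frac{g^2}2\log\big(g\sqrt{q-1/4}/\gamma_0\big)+O(g)$.

We note three consequences.

1. By [Ma, Corollary 4.3], almost every ordinary ppav is isomorphic, without its polarization, to a product of elliptic curves.
2. The conditional prediction of [LT] holds with $h=g$ for odd $g$. For even $g$, almost all ppavs have no elliptic factor over $\mathbb F_p$, and the prediction holds only after base change.
3. Since $|A(\mathbb F_q)|\le C^g$, Theorem A determines the weighted mean of $|A(\mathbb F_q)|$. It is asymptotic to $(q-(-1)^g)^g$ for nonsquare $q$, and to $\frac12(\sqrt q+1)^{2g}$ for square $q$. This disproves Shmakov's conjecture [Sh] that it is asymptotic to $q^g/(1-q^{-1})$.

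### Method

Section 3 bounds the mass of every isogeny class, with a loss of $e^{O(g^2)}$. Section 4 treats the classes with $[\mathbb Q(\phi):\mathbb Q]\le2$, with a loss of only $e^{O(g)}$. This requires summing over all polarized Dieudonné modules in an isogeny class, which we do without classifying them. Section 5 combines the two estimates by gluing.

We use Tate's theorem, Dieudonné theory, maximal orders [Re], the classification of hermitian forms [Sc], and the known Tamagawa numbers of classical groups.

## 2. The mass formula

### 2.1 Masses of $G$-sets

Let a unimodular group $G$ with a Haar measure act on a set $X$ with compact open stabilizers. Put
$$\mu_G(X)=\sum_{x\in G\backslash X}\frac1{\mathrm{vol}(G_x)}.$$
The orbit–stabilizer formula gives two rules.

**(M1)** If the fibres of an equivariant map $X\to Y$ have at most $b$ elements, then $\mu_G(X)\le b\,\mu_G(Y)$. Equality holds if they all have exactly $b$ elements.

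**(M2)** Let $1\to G_1\to G\to G_2\to1$ be an exact sequence of unimodular groups with compatible measures. For an equivariant map $f$ from $X$ to a $G_2$-set $Y$,
$$\mu_G(X)=\sum_{y\in G_2\backslash Y}\frac{\mu_{G_1}(f^{-1}y)}{\mathrm{vol}(G_{2,y})}.$$

### 2.2 Triples and types

A *triple* $(A,\lambda,u)$ is a polarized abelian variety over $\mathbb F_q$ together with some $u\in\mathrm{Aut}(A,\lambda)$. By the class equation, the triples above a fixed $(A,\lambda)$ have total mass $1$. So $\mathrm{Iso}_g(q)$ is the mass of the principally polarized triples.

The algebra $K=\mathbb Q[\phi,u]$ is stable under the Rosati involution $\dagger$. It is therefore a product of CM or totally real fields $K_i$, of degrees $d_i$. The *type* $\tau$ of the triple is the multiset of the $2g$ joint eigenvalues $(\alpha,\zeta)$ of $(\phi,u)$. By Tate's theorem and Skolem–Noether, it determines $(A,u)$ up to isogeny. Let $\mathrm{Mass}(\tau,n)$ be the mass of the triples of type $\tau$ with $\deg\lambda=n$.

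Put $\theta=\phi+2qu$. Distinct pairs $(\alpha,\zeta)$ give distinct eigenvalues of $\theta$. Indeed, if $\zeta\ne\zeta'$, then some conjugate of $2q(\zeta-\zeta')$ has absolute value at least $2q>2\sqrt q$.

Thus $K=\mathbb Q[\theta]$, and $\tau$ is determined by the characteristic polynomial $f=\prod h_i^{m_i}$ of $\theta$, where $K_i=\mathbb Q[x]/(h_i)$. The roots $\theta_1,\dots,\theta_{2g}$ of $f$ have absolute value at most $3q$. So there are at most $e^{Cg^2}$ types of dimension $g$, and
$$\Delta:=\prod_{\theta_a\ne\theta_b}|\theta_a-\theta_b|\le e^{Cg^2}.$$
The integer $\Delta$ is divisible by $\prod_i|\mathrm{disc}\,h_i|^{m_i^2}$.

Let $E$ be the centralizer of $u$ in $\mathrm{End}^0(A)$. It is a product of central simple $K_i$-algebras of degrees $m_i$. Put
$$t=\sum_i\mathrm{Tr}_{K_i/\mathbb Q}\circ\mathrm{Trd},\qquad U=\{x\in E:x^\dagger x=1\}.$$
A CM factor $K_i$ contributes $\mathrm U(m_i)^{d_i/2}$ to $U(\mathbb R)$. For a real factor, $m_i$ is even and the contribution is the compact symplectic group $\mathrm{Sp}(m_i/2)^{d_i}$.

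### 2.3 Lattices

Fix a prime $\ell$, and write $n_\ell$ for the $\ell$-part of an integer $n$.

- If $\ell\ne p$, put $W=\mathbb Z_\ell$, $N=V_\ell A$ and $\Lambda=\mathbb Z_\ell[\phi,u]$.
- If $\ell=p$, put $W=W(\mathbb F_q)$, let $N$ be the covariant rational Dieudonné module, and put $\Lambda=W[F,V,u]$. We name the two semilinear operators so that $F^r=\phi$.

Put $B=W[1/\ell]$ and $D=\Lambda[1/\ell]$. For $\ell=p$, the algebra $D=\bigoplus_{i<r}(K\otimes B)F^i$ is cyclic over $K_p$. In all cases $E_\ell=\mathrm{End}_D(N)$ and $t(x)=\mathrm{Tr}_B(x|N)$.

Unless stated otherwise, lattices are $\Lambda$-stable and $\mathrm{Hom}$ means $\mathrm{Hom}_\Lambda$.

The polarization gives an alternating $\mathbb Q_\ell$-bilinear form $\psi$ on $N$; at $p$ we compose the usual form with $\mathrm{Tr}_{B/\mathbb Q_p}$. The ring $\Lambda$ is stable under adjoints. A lattice $M$ is *integral* if it is contained in its dual $M^\vee$. Its *degree* is then $\ell^{\,\mathrm{length}_W(M^\vee/M)}$.

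For an invertible $s=s^\dagger$ in $E_\ell$, put $\psi_s(x,y)=\psi(sx,y)$, with isometry group $U_s$. The *class* of $s$ is its orbit under $s\mapsto x^\dagger sx$. Let $X_\ell(s,n)$ be the set of $\psi_s$-integral lattices of degree $n_\ell$.

### 2.4 Measures

A nondegenerate symmetric form on a $\mathbb Q_\ell$-space defines a Haar measure, by requiring that the volumes of dual lattices have product $1$. We normalize Haar measures on groups through their Lie algebras. For $E_\ell^\times$ we use the form $t(xy)$, and for $U_s(\mathbb Q_\ell)$ we use $\frac12t(xy)$.

On $U(\mathbb R)$ we use the metric $-\frac12t(x^2)$, and call the volume $v(\tau)$. The fibrations over spheres give
$$\mathrm{vol}\,\mathrm U(m)=\prod_{j=1}^m\frac{(2\pi)^j}{(j-1)!},\qquad \mathrm{vol}\,\mathrm{Sp}(m)=\prod_{j=1}^m\frac{(2\pi)^{2j}}{2\,(2j-1)!}.\tag{1}$$

The form $\frac12t$ is rational, so the product of these local measures is the Tamagawa measure. The Tamagawa number of $U_s$ is $2^c$, where $c$ is the number of CM factors of $K$.

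The rational polarizations of $(A,u)$ are the $\lambda s$ with $s=s^\dagger\in E$ positive. The triples of degree $n$ quasi-isogenous to $(A,\lambda s,u)$ form the groupoid $U_s(\mathbb Q)\backslash\prod'_\ell X_\ell(s,n)$; compare [Ko]. Hence
$$\mathrm{Mass}(\tau,n)=\frac{2^c}{v(\tau)}\sum_s\prod_\ell\mu_{U_s}\big(X_\ell(s,n)\big).\tag{2}$$
Here $s$ runs over the positive global classes, and the product is taken in increasing order of $\ell$.

By the Hasse principle, a positive global class is determined by its local classes. Therefore
$$\mathrm{Mass}(\tau,n)\le\frac{2^c}{v(\tau)}\prod_\ell P_\ell,\qquad P_\ell:=\sum_{\text{local classes }s}\mu_{U_s}\big(X_\ell(s,n)\big).\tag{3}$$

If $\ell\nmid2p\Delta n$, then $\Lambda$ is étale over $\mathbb Z_\ell$ and there is exactly one self-dual lattice up to isometry. Its isometry group is reductive over $\mathbb Z_\ell$. So $P_\ell$ is the Euler factor at $\ell$ of
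$$\prod_{K_i\text{ CM}}\ \prod_{j=1}^{m_i}L(j,\chi_i^j)\cdot\prod_{K_i\text{ real}}\ \prod_{j=1}^{m_i/2}\zeta_{K_i}(2j),\tag{4}$$
where $\chi_i$ is the quadratic character of $K_i$ over its maximal real subfield.

## 3. A bound for every type

Let $g_i=d_im_i/2$ be the dimension of the part of $A$ belonging to $K_i$.

**Proposition 3.1.** For every type $\tau$ of dimension $g$ and every $n\ge1$,
$$\mathrm{Mass}(\tau,n)\le e^{Cg^2}\,n^{Cg}\,g^{\sum_i g_i^2/d_i}.$$

We first count unpolarized lattices, following ideas of Yun [Yu] and [LT, §3].

**Lemma 3.2.** Let $\theta$ be a semisimple endomorphism of a $\mathbb Q_\ell$-space, with integral eigenvalues $\theta_a$ listed with multiplicity. Put $\mathfrak d=\prod_{\theta_a\ne\theta_b}|\theta_a-\theta_b|_\ell^{-1}$. Let $O$ be the maximal order of $\mathbb Q_\ell[\theta]$, and let $L$ be an $O$-lattice. Then at most $\mathfrak d^5$ of the $\mathbb Z_\ell[\theta]$-lattices $M$ satisfy $OM=L$.

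*Proof.* **A count of submodules.** Let $c_k$ be the number of submodules $J$ of index $\ell^k$ in $S=\mathbb Z_\ell[x]^m$. Given such a $J$ with $k\ge1$, put $J'=\{v\in S:\ell v\in J\}$ and $\ell^a=[J':J]>1$.

The image $\bar J\subset\mathbb F_\ell[x]^m$ also has index $\ell^a$. By Hermite normal form there are at most $m^a\ell^{ma}\le\ell^{2ma}$ possibilities for it, and it has $m$ generators. The module $J$ is generated by $\ell J'$ and lifts of these generators to $J'$. Each generator has at most $[J'\cap\ell S:\ell J']\le\ell^a$ lifts modulo $\ell J'$.

Thus $c_k\le\sum_{a=1}^k\ell^{3ma}c_{k-a}$, which gives
$$c_0+\dots+c_k\le2^k\ell^{3mk}\le\ell^{4mk}.$$

**The isotypic case.** Suppose $\theta$ has characteristic polynomial $h^m$ with $h$ irreducible. Put $R=\mathbb Z_\ell[\theta]$ and $b=|\mathrm{disc}\,h|_\ell^{-1}$. Then $\mathfrak d=b^{m^2}$ and $h'(\theta)O\subset R$.

The lattice $M$ contains an $O$-basis of $L$. Its $R$-span $M_0$ contains $h'(\theta)L$, so there are at most $[L:h'(\theta)L]^m=\mathfrak d$ possibilities for $M_0$. Moreover, $M$ is a submodule of index at most $b^m$ in $h'(\theta)^{-1}M_0\cong R^m$. By the count above, this leaves at most $\mathfrak d^4$ choices.

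**The general case.** Filter the space by its isotypic components, with characteristic polynomials $f_i$. The centralizer of $\theta$ acts transitively on $O$-lattices. Both $M\mapsto OM$ and $M\mapsto\bigoplus_i O\,\mathrm{gr}_iM$ are equivariant, so by (M1) their fibres have the same size.

The extensions of a lattice $M''$ by a lattice $M'$, inside the direct sum of their spaces, form the kernel of $x\mapsto\theta x-x\theta$ on $\mathrm{Hom}_{\mathbb Z_\ell}(M'',M'\otimes\mathbb Q_\ell/\mathbb Z_\ell)$. It follows that exactly $\prod_{i<j}|\mathrm{Res}(f_i,f_j)|_\ell^{-1}$ lattices have given graded pieces. Multiplying by the isotypic bounds proves the lemma. ∎

Put $G=E_\ell^\times$, and let $Y_\ell$ be the set of all lattices in $N$.

**Lemma 3.3.** We have $\mu_G(Y_\ell)\le(1-1/\ell)^{-2g}\Delta_\ell^6$ for $\ell\ne p$, and $\mu_G(Y_p)\le e^{Cg^2}$.

*Proof.* Let $O=O_K\otimes\mathbb Z_\ell$. For $\ell\ne p$, the $O$-lattices form one orbit. The stabilizer $\prod_i\mathrm{GL}_{m_i}(O_{K_i}\otimes\mathbb Z_\ell)$ has volume at least $(1-1/\ell)^{2g}\Delta_\ell^{-1}$. Now apply Lemma 3.2 and (M1).

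For $\ell=p$, the characteristic polynomial of $\theta$ over $\mathbb Q_p$ is $f^r$. So the fibres of $M\mapsto OM$ have size at most $\Delta^{5r^2}$.

The lattice $OM$ is stable under $\Lambda_0=\bigoplus_{i<r}(O\otimes W)F^i$. Choose a maximal order $\mathfrak M\supset\Lambda_0$ of $D$. If $x=\sum x_iF^i\in\mathfrak M$, then $\mathrm{Trd}(xF^{r-i}w)$ is integral for every $w\in W$. This gives $\phi x_i\in O\otimes W$, and hence $q\mathfrak M\subset\Lambda_0$. So the fibres of $OM\mapsto\mathfrak MM$ have size at most $q^{(2gr)^2}$.

The $\mathfrak M$-lattices form one $G$-orbit, whose stabilizer is the unit group of a maximal order $\mathfrak O\subset E_p$ [Re]. The different of $\mathfrak O$ over $O$ divides $p$. Therefore
$$\mathrm{vol}(\mathfrak O^\times)\ge\mathrm{vol}(1+p\mathfrak O)\ge p^{-2\dim E}\Delta^{-1}.$$
Since $\dim E\le4g^2$, rule (M1) finishes the proof. ∎

**Lemma 3.4.** We have $P_\ell\le|2|_\ell^{-4g^2}\,n_\ell^{Cg}\,\mu_G(Y_\ell)$.

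*Proof.* Let $E^+$ be the $\dagger$-symmetric part of $E_\ell$, and put $\Sigma=E^+\cap G$. Identify the tangent space at $s\in\Sigma$ with $s^{-1}E^+$, the space of $\psi_s$-self-adjoint elements. The form $t(xy)$ on these spaces defines a $G$-invariant measure $\rho$ on $\Sigma$.

The differential of $x\mapsto x^\dagger sx$ at $1$ kills $\mathrm{Lie}\,U_s$ and is multiplication by $2$ on $s^{-1}E^+$. So for every lattice $M$,
$$\frac1{\mathrm{vol}(U_s\cap G_M)}\le|2|_\ell^{-4g^2}\,\frac{\rho(G_M\cdot s)}{\mathrm{vol}(G_M)}.$$
Summing over the $G$-orbits of pairs $(s,M)$ gives
$$P_\ell\le|2|_\ell^{-4g^2}\sum_{M\in G\backslash Y_\ell}\frac{\rho(\Sigma_M)}{\mathrm{vol}(G_M)},\qquad\Sigma_M=\{s:M\in X_\ell(s,n)\}.$$

The set $\Sigma_M$ lies in the $\mathbb Z_\ell$-lattice $H=\{y\in E^+:\psi(yM,M)\subset\mathbb Z_\ell\}$. At $s\in\Sigma_M$, the density of $\rho$ with respect to the Haar probability measure of $H$ is $\mathrm{vol}(s^{-1}H)$.

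Take duals with respect to $\psi_s$. Then $s^{-1}H$ is the self-adjoint part of $\mathrm{Hom}(M,M^\vee)$. It contains the self-adjoint part of $\mathrm{Hom}(M^\vee,M)$ with index at most $[M^\vee:M]^{2\dim_{\mathbb Q_\ell} N}\le n_\ell^{Cg}$. This smaller lattice lies in $\mathrm{End}(M)$, so $t(xy)$ is integral on it and its volume is at most $1$. Hence $\rho(\Sigma_M)\le n_\ell^{Cg}$. ∎

*Proof of Proposition 3.1.* We estimate the factors in (3). By (1), $2^c/v(\tau)\le e^{Cg^2}g^{\sum g_i^2/d_i}$.

Let $\mathcal S$ be the set of primes dividing $2p\Delta n$. Then
$$\prod_{\ell\in\mathcal S}(1-1/\ell)^{-1}\le|\mathcal S|+1\le Cg^2n.$$
Lemmas 3.3 and 3.4 now give $\prod_{\ell\in\mathcal S}P_\ell\le e^{Cg^2}n^{Cg}$.

Outside $\mathcal S$ we use (4). The values at integers $\ge2$ contribute at most $C^g$. The class number formula gives $L(1,\chi_i)\le(2\pi)^{d_i/2}h(K_i)$, and Minkowski's bound gives $h(K_i)\le|\mathrm{disc}\,K_i|\,\zeta(2)^{d_i}$. So $\prod_iL(1,\chi_i)\le C^g\Delta$. Removing the Euler factors in $\mathcal S$ costs at most $(Cg^2n)^g$. ∎

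## 4. Types of degree at most two

Call $\tau$ *small* if $K=\mathbb Q[\phi]$ and this is a field of degree $d\le2$. For fixed $q$ there are finitely many such $(K,\phi,u)$.

Define a positive integer $\delta$ as follows. If $d=1$, put $\delta=q$. If $d=2$, let $\delta_p$ be the $p$-part of $\mathrm{disc}\,\mathbb Z[\phi]$, and for $\ell\ne p$ let $\delta_\ell$ be the $\ell$-part of $\mathrm{disc}\,\mathbb Z[\phi,u]$.

**Proposition 4.1.** For a small type of dimension $g$,
$$\mathrm{Mass}(\tau,n)\le(2n)^{Cg}\,\delta^{g^2/4}/v(\tau).$$
If $u=\pm1$ and $\tau$ contains a ppav, then also $\mathrm{Mass}(\tau,1)\ge e^{-Cg}\,\delta^{g^2/4}/v(\tau)$.

The main work is local. Fix $(K,\phi,u)$ and a prime $\ell\mid2p\Delta$. These range over a finite set depending only on $q$.

At $\ell=p$ we now take $\Lambda=W[F,V]$. This does not change $D$, can only enlarge the set of lattices, and changes nothing if $u=\pm1$.

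The $D$-modules $N$ below are free over $K\otimes B$ and have even dimension $2g(N)$ over $B$.

### 4.1 Extensions

The next lemma is a local version of Milne's formula for $\mathrm{Ext}^1$ of abelian varieties [Mi]. Its value here is that the factor $\delta_\ell^{g_1g_2}$ does not depend on the lattices.

**Lemma 4.2.** Let $M_i\subset N_i$ be lattices and put $g_i=g(N_i)$, for $i=1,2$. Let $\mathcal E$ be the set of lattices $P\subset N_1\oplus N_2$ with $P\cap N_1=M_1$ and with projection $M_2$. Give $\mathrm{Hom}(N_2,N_1)$ and $\mathrm{Hom}(N_1,N_2)$ measures that are dual under $t(xy)$. Then
$$\mu_{\mathrm{Hom}(N_2,N_1)}(\mathcal E)=\delta_\ell^{g_1g_2}\,\mathrm{vol}\,\mathrm{Hom}(M_1,M_2).$$

*Proof.* Put $\mathcal H=\mathrm{Hom}_B(N_2,N_1)$ and $H_0=\mathrm{Hom}_W(M_2,M_1)$. Writing $P$ as a graph identifies $\mathcal E$ with $\partial^{-1}(H_1)/H_0$, where $\partial$ and $H_1$ are as follows.

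- For $\ell\ne p$, write $\Lambda=\mathbb Z_\ell[\gamma]$. Then $\partial x=\gamma x-x\gamma$ and $H_1=H_0$.
- For $\ell=p$, we have $\partial x=x-FxF^{-1}$ and $H_1=\mathrm{Hom}_W(FM_2,M_1)\cap\mathrm{Hom}_W(M_2,V^{-1}M_1)$.

The $\mathbb Q_\ell$-linear operator $\partial$ is semisimple, with kernel $\mathcal K=\mathrm{Hom}(N_2,N_1)$. Let $\partial'$ be its restriction to $\mathcal H'=\mathrm{im}\,\partial$. Let $\mathrm{pr}$ and $\mathrm{pr}'$ be the projections of $\mathcal H=\mathcal K\oplus\mathcal H'$. Then
$$\mu(\mathcal E)=\frac{[\partial'^{-1}(H_1\cap\mathcal H'):\mathrm{pr}'H_0]}{\mathrm{vol}(H_0\cap\mathcal K)}=\frac{|\det\partial'|_\ell^{-1}\,[H_1:H_0]}{\mathrm{vol}(\mathrm{pr}\,H_1)}.\tag{5}$$
Under the pairing $\mathrm{Tr}_{\mathbb Q_\ell}(xy)$, the dual of $\mathrm{pr}\,H_1$ is $H_1^*\cap\mathrm{Hom}(N_1,N_2)$.

For $\ell\ne p$ this dual is $\mathrm{Hom}(M_1,M_2)$, and $|\det\partial'|_\ell^{-1}=\delta_\ell^{g_1g_2}$. This proves the lemma in that case.

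For $\ell=p$, the quotient $M_i/FM_i$ has dimension $g_i$ over $\mathbb F_q$. Bases adapted to $FM_i\subset M_i$ show that
$$H_1^*=\mathrm{Hom}_W(M_1,FM_2)+\mathrm{Hom}_W(V^{-1}M_1,M_2)=\{y\in\mathrm{Hom}_W(M_1,M_2):y(FM_1)\subset FM_2\}.$$
So $[H_1:H_0]=q^{g_1g_2}$, and the dual of $\mathrm{pr}\,H_1$ is again $\mathrm{Hom}(M_1,M_2)$. On $D$-linear maps we have $\mathrm{Tr}_{\mathbb Q_p}=rt$. Hence
$$\mathrm{vol}(\mathrm{pr}\,H_1)^{-1}=|r|_p^{\dim\mathcal K}\,\mathrm{vol}\,\mathrm{Hom}(M_1,M_2).$$

The characteristic polynomial of $x\mapsto FxF^{-1}$ is $\prod(X^r-\alpha/\beta)$, where $\alpha$ and $\beta$ run over the eigenvalues of $\phi$ on the $B$-spaces $N_1$ and $N_2$. Therefore
$$|\det\partial'|_p^{-1}=|r|_p^{-\dim\mathcal K}\prod_{\alpha\ne\beta}|1-\alpha/\beta|_p^{-1}=|r|_p^{-\dim\mathcal K}(\delta_p/q)^{g_1g_2}.$$
Substituting into (5) finishes the proof. ∎

### 4.2 The local estimate

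A *space* is a module $N$ as above with a nondegenerate alternating form $\psi$ that induces the given involution on $D$. Write $U(N)$ for its isometry group.

A lattice is *maximal* if it is maximal among integral lattices. Let $\mu^{\max}(N)$ and $\mu^{1}(N)$ be the $U(N)$-masses of the maximal lattices and of the self-dual lattices, respectively.

**Proposition 4.3.** Put $g=g(N)$. Then $\mu^{\max}(N)\le C^{g+1}\delta_\ell^{g^2/4}$. If $N$ has a self-dual lattice, then $\mu^1(N)\ge C^{-g-1}\delta_\ell^{g^2/4}$.

*Proof.* We use induction on the dimension, in the spirit of Siegel's and Weil's computations of volumes.

Put $I=D^2$, let $I'$ be its dual, and put $g_1=g(I)$. We need two facts from the local classification of hermitian forms. There are finitely many spaces of each dimension. Every space of sufficiently large dimension decomposes as
$$N=(I\oplus I')\perp N_0,$$
with $I$ and $I'$ totally isotropic. Put $g_0=g(N_0)=g-2g_1$. We shall prove
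$$\mu^{\max}(N)\le C\,\delta_\ell^{g_0g_1}\mu^{\max}(N_0),\qquad\mu^1(N)\ge C^{-1}\delta_\ell^{g_0g_1}\mu^1(N_0).\tag{6}$$
Since $(g^2-g_0^2)/4=g_0g_1+g_1^2$, the proposition follows from (6) and Step 1 below.

**Step 1: maximal lattices and the base case.** Let $M$ be maximal. The lattice $M+(\ell M^\vee\cap\ell^{-1}M)$ is integral, so it equals $M$. This forces $\ell M^\vee\subset M$.

It follows that a fixed space has finitely many orbits of maximal lattices. Indeed, it contains finitely many isomorphism classes of lattices, by Jordan–Zassenhaus. On each of them, the integral forms of bounded degree form a compact set with open orbits. This settles the base case.

Put $J=M\cap I$. The lattice $M+(M^\vee\cap I)$ is integral, so $M^\vee\cap I=J$. By duality, both $M$ and $M^\vee$ project onto the dual lattice $J^\vee\subset I'=N/I^\perp$.

Let $M_0$ be the image of $M\cap I^\perp$ in $N_0$. Its dual is the image of $M^\vee\cap I^\perp$. So $M_0^\vee/M_0\cong M^\vee/M$, compatibly with $\Lambda$ and the forms. Thus $M_0$ is maximal, and it is self-dual if $M$ is. By induction, $[M^\vee:M]\le C$.

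Fix representatives $J$ of the finitely many isomorphism classes of lattices in $I$, including $\Lambda^2$. Choose $a$ so that multiplication by $\ell^a$ on each $J$ factors through a free $\Lambda$-module. Then $\ell^a$ times any homomorphism out of $J$ lifts along any surjection.

**Step 2: unfolding.** Let $T$ be the space of alternating forms on $I$ that are compatible with the involution. Define
$$\Psi:\mathrm{Hom}(I,N)\to T,\qquad\Psi(\iota)=\iota^*\psi.$$
Let $\Omega$ be the set of injective $\iota$ with $\Psi(\iota)=0$. By Witt's theorem, $\Omega=U(N)/Q$, where $Q=U(N_0)\ltimes\mathcal R$ is unimodular and
$$1\to Z\to\mathcal R\to\mathrm{Hom}(N_0,I)\to1,\qquad Z=\{1+z:z\in\mathrm{Hom}(I',I),\ z+z^\dagger=0\}.$$

Give $\mathrm{Hom}(I,N_0)$ and $\mathrm{Hom}(N_0,I)$ dual measures. Fix measures on $Z$, $T$ and $\mathrm{Hom}(I,I\oplus I')$, independently of $N$. These choices give measures on $Q$ and $\mathrm{Hom}(I,N)$, and a quotient measure $\omega$ on $\Omega$.

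The fibre measure $d\iota/d\Psi$ on $\Omega$ is also invariant, so $\omega=c_0\,d\iota/d\Psi$. The constant $c_0$ does not depend on $N$. To see this, note that $\mathrm{Lie}\,U(N)$ is the orthogonal sum of
$$\mathrm{Lie}\,U(N_0),\qquad\mathrm{Lie}\,U(I\oplus I'),\qquad\mathrm{Hom}(I,N_0)\oplus\mathrm{Hom}(N_0,I).$$
The last summand is embedded by $x\mapsto x-x^\dagger$, and on it the form $\frac12t$ is exactly the duality pairing $t(xy)$. Comparing the two measures at the inclusion $I\subset N$, only the fixed summand $\mathrm{Lie}\,U(I\oplus I')$ contributes to $c_0$.

Put $\Omega(J,M)=\{\iota\in\Omega:\iota^{-1}M=J\}$. Decomposing this set into $U(N)_M$-orbits gives
$$\frac{\omega(\Omega(J,M))}{\mathrm{vol}\,U(N)_M}=\mu_Q\big(\{M'\in U(N)\cdot M:M'\cap I=J\}\big).\tag{7}$$

**Step 3: if $M$ is maximal and $M\cap I=J$, then $\omega(\Omega(J,M))\asymp\mathrm{vol}\,\mathrm{Hom}(J,M_0)$.**

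Put $H=\mathrm{Hom}(J,M)$. The lattice $M$ has a filtration with graded pieces $J$, $M_0$ and $J^\vee$. The corresponding graded pieces of $H$ are:

- $\mathrm{End}(J)$;
- a subgroup of $\mathrm{Hom}(J,M_0)$ of index at most $|\mathrm{Ext}^1_\Lambda(J,J)|$;
- a subgroup of $\mathrm{Hom}(J,J^\vee)$ containing $\ell^a\mathrm{Hom}(J,J^\vee)$.

Hence $\mathrm{vol}\,H\asymp\mathrm{vol}\,\mathrm{Hom}(J,M_0)$. It remains to show that $\omega(\Omega(J,M))\asymp\mathrm{vol}\,H$.

Let $T_J\subset T$ be the lattice of forms that are integral on $J$. Call $\iota\in H$ *primitive* if $J/\ell J\to M/\ell M$ is injective. For such $\iota$, the dual map $M^\vee\to J^\vee$ is surjective. By Step 1, for each $\beta\in T_J$ there is then an $x\in H$ with $\psi(xv,\iota w)=\ell^{a+1}\beta(v,w)$. This gives $d\Psi_\iota(x)=2\ell^{a+1}\beta$. So with $b=a+3$,
$$\ell^{b-1}T_J\subset d\Psi_\iota(H)\subset T_J.$$

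We have $\Psi(\iota+\ell^bx)=\Psi(\iota)+\ell^b\big(d\Psi_\iota(x)+\ell^b\Psi(x)\big)$. By Hensel's lemma, $\Psi$ carries the uniform measure on the ball $\iota+\ell^bH$ to the uniform measure on $\Psi(\iota)+\ell^b\,d\Psi_\iota(H)$.

So the $\omega$-measure of the part of $\Omega$ in this ball is at most $C$ times the volume of the ball. It is at least $C^{-1}$ times that volume if $\Psi(\iota)\in\ell^{2b}T_J$. This proves the upper bound. For the lower bound, we need a proportion at least $C^{-1}$ of $H$ to be primitive with $\Psi(\iota)\in\ell^{2b}T_J$.

Let $\iota_0$ be the inclusion of $J$, and choose a $\mathbb Z_\ell$-linear retraction $\varrho:M\to J$. The subgroup
$$H'=\{x\in H:\varrho x\equiv0\bmod\ell,\quad d\Psi_{\iota_0}(x)\in\ell^{2b}T_J\}$$
has index at most $C$. For $x\in H'$, the map $\iota_0+x$ is primitive, and $\Psi(\iota_0+x)=\Psi(x)$ in the fixed finite group $\bar T=T_J/\ell^{2b}T_J$.

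By Ramsey's theorem there is a $k$, depending only on $|\bar T|$, with the following property. Among any $x_1,\dots,x_k\in H'$ one can choose $2|\bar T|$ terms on which $\Psi(x_i)\in\bar T$ is constant and $\Psi(x_i+x_j)-\Psi(x_i)-\Psi(x_j)\in\bar T$ is constant for $i\ne j$. Since $\Psi$ is quadratic, it vanishes in $\bar T$ on the sum of these terms.

Now take the $x_i$ independent and uniform in $H'$. Each nonempty subsum is uniform, and at least one of them is a zero. So the zeros of $\Psi:H'\to\bar T$ have density at least $2^{-k}$. This completes Step 3.

**Step 4: the upper bound in (6).** Fix $J$ and a maximal lattice $M_0\subset N_0$. Let $X(J,M_0)$ be the set of maximal lattices $M$ that give rise to them. Every orbit of maximal lattices contains an $M$ with $M\cap I$ among our representatives $J$. By (7), Step 3 and (M2), it therefore suffices to prove
$$\mu_{\mathcal R}(X(J,M_0))\le C\,\delta_\ell^{g_0g_1}\,\mathrm{vol}\,\mathrm{Hom}(J,M_0).$$

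The map $M\mapsto P=M\cap I^\perp$ takes values in the set $\mathcal E$ of Lemma 4.2, with sublattice $J$ and quotient $M_0$. By that lemma and (M2), we need only show that each fibre has $Z$-mass at most $C$.

A lattice $M$ in the fibre over $P$ is given by a section $J^\vee\to N/P$. By integrality, two such sections differ by a homomorphism $J^\vee\to(I\oplus M_0^\vee)/P$. The target is an extension of $M_0^\vee/M_0$ by $I/J$. So the homomorphisms induced by $\mathrm{Hom}(I',I)$ form a subgroup of index at most
$$|\mathrm{Ext}^1_\Lambda(J^\vee,J)|\cdot|\mathrm{Hom}(J^\vee,M_0^\vee/M_0)|\le C.$$

The fibre thus splits into at most $C$ classes, within each of which $M'=(1+z)M$ for some $z\in\mathrm{Hom}(I',I)$. Integrality of $M$ and $M'$ gives $z+z^\dagger\in\mathrm{Hom}(J^\vee,J)$. Hence
$$z\in\tfrac12(z-z^\dagger)+\tfrac12\mathrm{Hom}(J^\vee,J).$$
The group $1+\mathrm{Hom}(J^\vee,J)$ fixes $M$, so there are at most $C$ orbits under $Z$. Each has the fixed stabilizer $Z\cap(1+\mathrm{Hom}(J^\vee,J))$. This proves the upper bound.

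**Step 5: the lower bound in (6).** Take $J=\Lambda^2$ and a self-dual $M_0$. The lattice $J\oplus M_0\oplus J^\vee$ is self-dual. Its stabilizer in $\mathcal R$ has volume at most $C\,\mathrm{vol}\,\mathrm{Hom}(M_0,J)$.

Apply Lemma 4.2 with sublattice $M_0$ and quotient $J$. Since $J$ is free, there is a single orbit, and we obtain
$$\frac1{\mathrm{vol}\,\mathrm{Hom}(M_0,J)}=\delta_\ell^{g_0g_1}\,\mathrm{vol}\,\mathrm{Hom}(J,M_0).$$
The lower bound now follows from (7), Step 3 and (M2). ∎

*Proof of Proposition 4.1.* Suppose first that $\ell\mid2p\Delta$. By Witt decomposition there are at most $C$ local classes $s$. An integral lattice of degree $n_\ell$ has index at most $n_\ell^r$ in some maximal lattice. A maximal lattice has at most $n_\ell^{Cg}$ sublattices of such index. Applying (M1) to the set of these pairs, Proposition 4.3 gives
$$P_\ell\le C^g\,n_\ell^{Cg}\,\delta_\ell^{g^2/4}.$$

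At all other primes $\delta_\ell=1$. For those dividing $n$, Lemmas 3.3 and 3.4 give $P_\ell\le n_\ell^{Cg}$. By (4), the product over the remaining primes is at most $Cn$, and it is at least $C^{-1}$ when $n=1$.

The upper bound now follows from (3). For the lower bound, keep only the class of a principal polarization in (2), and apply the second part of Proposition 4.3. ∎

For a small type, put $\eta=1$ if $K$ is real and $\eta=0$ otherwise. Stirling's formula and (1) give
$$\log\frac{\delta^{g^2/4}}{v(\tau)}=\eta\,\frac g2\log g+O(g)+\begin{cases}g^2\log(g\,q^{1/4}/\gamma_0),&d=1,\\[2pt] \frac{g^2}2\log\big(g\sqrt\delta/(2\gamma_0)\big),&d=2.\end{cases}\tag{8}$$

## 5. Proof of Theorems A, B and D

We treat three families of triples together.

| Family | $d_0$ | $\gamma_0\beta$ | Main types (all with $u=\pm1$) |
|---|---|---|---|
| all, $q$ a square | $1$ | $q^{1/4}$ | $\phi=\pm\sqrt q$ |
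| all, $q$ not a square | $2$ | $\sqrt q$ | $\phi^2=(-1)^gq$ |
| ordinary | $2$ | $\sqrt{q-1/4}$ | $\phi^2\pm\phi+q=0$ |

In each family, every Frobenius eigenvalue has degree at least $d_0$. So $d_i\ge d_0$ always, and a factor with $d_i=d_0$ is small. Put
$$\Phi(x)=\frac{x^2}{d_0}\log(\beta x).$$

Every main type contains a ppav. Indeed, the required elliptic curves exist by Honda–Tate theory. A principally polarized surface with $\phi^2=q$ is obtained by Weil restriction from an elliptic curve over $\mathbb F_{q^2}$ with Frobenius $q$. We then take powers.

Let $\mathfrak m$ be the mass of the principally polarized triples of the main types. By Proposition 4.1 and (8),
$$\log\mathfrak m=\Phi(g)+\eta\,\tfrac g2\log g+O(g).$$

**Claim.** The other principally polarized triples in the family have total mass $O(\varepsilon_g\mathfrak m)$.

We may assume that $g$ is large. There are three cases.

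**(i) No factor has $d_i=d_0$ and $g_i\ge g/2$.** Then $g_i/d_i\le2g/(3d_0)$ for every $i$. By Proposition 3.1 and the bound on the number of types, the total mass is at most $e^{Cg^2}g^{2g^2/(3d_0)}$. This is $O(\varepsilon_g\mathfrak m)$.

**(ii) A factor $K_1$ has degree $d_0$ and dimension $g-k$, with $1\le k\le g/2$.** Let $A_1,A_2\subset A$ be the abelian subvarieties belonging to $K_1$ and to the remaining factors. They are orthogonal complements for $\lambda$. So both restricted polarizations $\lambda_1,\lambda_2$ have kernel $A_1\cap A_2$.

Let $n$ be the order of this group scheme. It is killed by $h_1(\theta)$, which acts on $A_2$ as an isogeny of degree at most $(6q)^{4k}$. Hence $n\le C^k$.

The triple, with its isomorphisms, is determined by its two restrictions and the kernel of $A_1\times A_2\to A$. This kernel is a subgroup scheme of $\ker\lambda_1\times\ker\lambda_2$. Through geometric points and Dieudonné modules, it is determined by a subgroup of an abelian group of order at most $n^{2r}$. So there are at most $e^{Ck^2}$ choices for it.

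For fixed $k$, the mass is therefore at most
$$e^{Ck^2}\sum_{n\le C^k}\ \sum_{\tau_1,\tau_2}\mathrm{Mass}(\tau_1,n)\,\mathrm{Mass}(\tau_2,n).$$
Apply Proposition 4.1 and (8) to $\tau_1$, and Proposition 3.1 to $\tau_2$. The logarithm of this bound is at most
$$\Phi(g-k)+\frac g2\log g+\frac{k^2}{d_0}\log g+Ckg\ \le\ \Phi(g)+\frac g2\log g-k(g-k)(\log g-C).$$
Here we used $2/d_0\ge1$ and $g\le2(g-k)$. Since $k(g-k)\ge g-1$, the sum over $k$ is $O(\varepsilon_g\mathfrak m)$.

**(iii) The algebra $K$ is a field of degree $d_0$, and the type is not main.** There are at most $C$ such types, and none in the first family.

In the second family, a nonzero trace of $\phi$ gives $\delta<4q$. If the trace is zero and $u\ne\pm1$, then $p=3$, $K=\mathbb Q(\sqrt{-3})$ and $\delta=q<4q$.

In the third family, a trace other than $\pm1$ gives $\delta<4q-1$. If $u\ne\pm1$, then $\delta\le4<4q-1$.

By Proposition 4.1 and (8), all these types have mass at most $e^{-g^2/C}\mathfrak m$.

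The only remaining case is $\phi^2=-q$ in the second family with $g$ even, because $\phi^2=q$ forces $g$ to be even. This type has the same $\delta=4q$ as the main type, but it has $\eta=0$ instead of $\eta=1$. So its mass is $O(\varepsilon_g\mathfrak m)$. The claim is proved.

Call a ppav in the family exceptional if its Frobenius is not of a main type, or if it has an automorphism other than $\pm1$. Each exceptional ppav contributes at least $1/2$ to the mass bounded in the claim. So there are $O(\varepsilon_g\mathfrak m)$ of them. The ppavs whose Frobenius is of a main type have mass $\mathfrak m/2$. Theorems A, B and D follow. ∎

## 6. Proof of Theorem C

By Theorem A it suffices to compute $S_g(q)$. We use three known mass formulas.

**(a)** The superspecial ppavs over $\bar{\mathbb F}_p$ have mass $\prod_{j=1}^g\frac12|\zeta(1-2j)|\,(p^j+(-1)^j)$. This is due to Hashimoto–Ibukiyama and Ekedahl [Ek].

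**(b)** Let $K$ be real quadratic and $g$ even. Consider the totally definite form of $\mathrm{Sp}_g$ over $K$ that is split at all finite places. Its mass at hyperspecial level is $\prod_{j=1}^{g/2}\frac14\zeta_K(1-2j)$. This is due to Shimura; see [GHY].

**(c)** Let $K$ be imaginary quadratic and $g$ odd. The positive definite unimodular hermitian $O_K$-lattices of rank $g$ have total mass $\prod_{j=1}^g\frac12|L(1-j,\chi^j)|$ [HK].

Every superspecial ppav has a unique model over $\mathbb F_{p^2}$ with $\phi=p$, and a unique one with $\phi=-p$. All its automorphisms are defined on these models, and every dominant ppav over $\mathbb F_{p^2}$ arises in this way. So (a) gives the formula for $q=p^2$.

Now let $q=p$ and $R=\mathbb Z[\phi]$. Then $\Lambda=R_\ell$ for every $\ell$, including $p$. Write $\psi_s=\mathrm{Tr}_{K/\mathbb Q}(h/2\phi)$. The $K_\ell$-valued form $h$ is alternating for even $g$ and hermitian for odd $g$. A lattice is self-dual exactly when $M=\{x:h(x,M)\subset R_\ell\}$.

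For even $g$ there is one global class $s$, and $U$ is the group in (b). For odd $g$, take $A=E_0^g$ with $\mathrm{End}(E_0)=R$. Then (2) is the mass formula for positive definite self-dual hermitian $R$-lattices of rank $g$. If $R=O_K$, the theorem follows from (b) and (c).

It remains to treat $(-1)^gp\equiv1\pmod4$. Then $2$ is unramified in $K$, the order $R$ is maximal away from $2$, and $R_2=\mathbb Z_2+2O$ with $O=O_K\otimes\mathbb Z_2$.

Let $G_k$ be the isometry group of the nondegenerate form of rank $k$ over $O/2O$, alternating for even $g$ and hermitian for odd $g$. Let $s_k$ be the number of invertible $k\times k$ matrices over $\mathbb F_2$ that are alternating (for even $g$) or symmetric (for odd $g$). Write $|G|'$ for the odd part of $|G|$. Define
$$c_g(p)=\sum_{a+b=g}\frac{|G_g|'}{|G_a|'\,|G_b|'}\cdot\frac{s_a\,|G_a|}{|\mathrm{GL}_a(\mathbb F_2)|},\tag{9}$$
where $a,b\ge0$, and both are even if $g$ is even.

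Let $M$ be a self-dual $R_2$-lattice. Put $L=OM$ and $L^*=\{x:h(x,L)\subset O\}$. Then
$$2L^*\subset M\subset L\subset L^*.$$
The $\mathbb F_2$-subspace $M/2L^*$ has half the dimension of $L/2L^*$ and spans it over $O/2O$. So $L/2L^*$ is free over $O/2O$, say of rank $a$, and $M/2L^*$ is an $\mathbb F_2$-form of it on which $h$ takes values in $\mathbb F_2$. Conversely, every such $\mathbb F_2$-form gives a self-dual lattice. Counting bases by their Gram matrices shows that there are $s_a|G_a|/|\mathrm{GL}_a(\mathbb F_2)|$ of them.

For each $a$ there is one isometry class of $L$. Its stabilizer is a parahoric subgroup with reductive quotient $G_a\times G_b$. Comparing indices of Iwahori subgroups, the ratio of the hyperspecial volume to its volume is $|G_g|'/(|G_a|'|G_b|')$. Hence $P_2$ is $c_g(p)$ times the factor at $2$ in (b) or (c). This settles even $g$.

For odd $g$, each local class at $2$ comes from exactly one positive global class that has self-dual lattices at all odd primes, because the product formula determines the class at $p$. The two classes at $p$ differ by a unit scalar, since $g$ is odd, so they contribute the same local factor. Thus $S_g(p)$ is $c_g(p)$ times the mass in (c). ∎
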